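\documentclass[preprint]{elsarticle}
\usepackage{amsmath, amssymb, amsthm}

\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\DeclareMathOperator{\rank}{rank}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\begin{frontmatter}

\title{Constructive Exponential Bounds for Multicolour Ramsey Numbers and for the Shannon Capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive two explicit constructions from a $2$-adic form of the $p$-rank bound for cliques.

The first is a colouring of the edges of a complete graph on at least $2^{(t-3)(\ell-\log_2 t)/2}$ vertices with $\ell$ colours and no monochromatic $K_t$. With $\lfloor\log_2 t\rfloor$ colours it already has at least $2^{t-4}$ vertices. Earlier explicit colourings had $2^{t^c\ell}$ vertices for a constant $c<1$. If $\ell/\log t\to\infty$, then our exponent is $(1/2-o(1))t\ell$, the same as that of the probabilistic constructions.

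The second is a graph on $2^{O(t\log t)}$ vertices whose independence number is less than $t$ and whose Shannon capacity is exponential in $t$.
\end{abstract}

\end{frontmatter}

\section{Introduction}

Finding explicit graphs that are as good as random ones is among the oldest problems of Ramsey theory. Erd\H{o}s \cite{Erdos1947} showed that there are graphs on $2^{t/2}$ vertices without a clique or coclique of size $t$, and he offered a prize for a construction with $(1+c)^t$ vertices, see \cite{Chung1998}. The same problem for more than two colours has been studied as well \cite{Alon1998,Grolmusz2000}. In this paper we solve it when the number of colours is at least logarithmic in $t$. Erd\H{o}s's case of two colours, and the case of any other fixed number of colours, remain open.

Our first result concerns edge colourings. An \emph{$\ell$-colouring} of $K_n$ assigns one of $\ell$ colours to each edge. The \emph{Ramsey number} $r(t;\ell)$ is the least $n$ such that every $\ell$-colouring of $K_n$ contains a monochromatic $K_t$. We call a family of colourings or graphs \emph{explicit} if the vertices have short names from which the colour or adjacency of a pair can be computed in time polynomial in $\log n$. All logarithms are to base $2$.

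\begin{theorem}\label{thm_ramsey}
  Let $t\geq 5$ and $\ell\geq 1$, and put $N=t-3$. There is an explicit $\ell$-colouring of $K_n$ without a monochromatic $K_t$ for the following values of $n$.
  \begin{enumerate}[(a)]
    \item If $2^{\ell+1}\leq N$, then $n=\binom{N}{2^\ell-1}$.
    \item If $2^{\ell+1}>N$, then $n=\lceil R^N/2\rceil$, where $R=\big\lceil\sqrt{2^{\ell+1}/N}\,\big\rceil$.
  \end{enumerate}
  In case (b) we have
  \begin{align}\label{eq:main}
    n\geq 2^{t-4} \qquad\text{and}\qquad n\geq 2^{(t-3)(\ell-\log t)/2}.
  \end{align}
\end{theorem}

Part (b) applies as soon as $\ell\geq\lfloor\log t\rfloor$. The colouring is easy to describe: the vertices are points of $\bbZ^N$, and the colour of a pair is the exponent of $2$ in its squared distance.

The algebraic constructions of Frankl and Wilson \cite{Frankl1981}, Alon \cite{Alon1998} and Grolmusz \cite{Grolmusz2000} have quasi-polynomially many vertices for fixed $\ell$; see \cite{Ihringer2026,Verbeken2026} for recent algebraic work on two colours. The best previous explicit bound that we know comes from two-source extractors. Following Chattopadhyay and Zuckerman \cite{Chattopadhyay2019}, Li \cite{Li2023} constructed $2$-colourings on $2^{t^c}$ vertices for some constant $c<1$. Lexicographic products of these give $2^{t^c\lfloor\ell/2\rfloor}$ vertices for $\ell$ colours. Theorem \ref{thm_ramsey} replaces the exponent $t^c\ell$ by $\Omega(t\ell)$ whenever $\ell\geq 2\log t$.

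One can also compare with the bounds that are not constructive. Taking products of random $2$-colourings gives $r(t;\ell)\geq 2^{(1/4-o(1))t\ell}$ for large $t$ and $\ell$ \cite{Lefmann1987}. Conlon and Ferber \cite{Conlon2021} improved the constant $1/4$, Wigderson \cite{Wigderson2021} raised it to $3/8$, Sawin \cite{Sawin2022} to $0.3837$, and Brada\v{c} \cite{Bradac2026} to $1/2$. By \eqref{eq:main}, our explicit colourings reach the constant $1/2$ when $t\to\infty$ and $\ell/\log t\to\infty$. So in this range they match the last bound to first order in the exponent, although they do not improve it.

Our second result concerns zero-error communication. In the \emph{strong power} $G^k$ of a graph $G$, two distinct $k$-tuples of vertices are adjacent if they are equal or adjacent in each coordinate. The \emph{Shannon capacity} of $G$ is $\Theta(G)=\sup_k\alpha(G^k)^{1/k}$, where $\alpha$ denotes the independence number. Erd\H{o}s, McEliece and Taylor \cite{Erdos1971} and Alon and Orlitsky \cite{Alon1995} related $\Theta(G)$ to Ramsey numbers. Using random graphs, the latter authors showed that $\Theta(G)$ can be exponential in $\alpha(G)$. We obtain such graphs explicitly.

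\begin{theorem}\label{thm_shannon}
  Let $0<\varepsilon<1$ be fixed and let $t\geq 5$. There is an explicit graph $G$ on $2^{O(\varepsilon^{-1}t\log t)}$ vertices with
  \begin{align*}
    \alpha(G)<t \qquad\text{and}\qquad \Theta(G)\geq 2^{(1-\varepsilon)(t-3)/2}.
  \end{align*}
\end{theorem}

In the same way, the graphs of \cite{Li2023} only give $\Theta(G)\geq 2^{\Omega(t^c)}$.

The two theorems rest on an argument that Ihringer, Sin and Xiang \cite{Ihringer2018} used for partial spreads and partial ovoids. A clique gives a submatrix $J-I$ of the adjacency matrix, where $J$ is the all-ones matrix and $I$ is the identity matrix, so its size is at most the $p$-rank plus one. They also bound a $p$-rank by the rational rank of an integer matrix that is congruent to the adjacency matrix modulo $p$. We combine these two steps, but we only ask for the congruence on the clique, and we allow a common power of $p$ to be removed first.

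\begin{lemma}\label{lem:rank_bound}
  Let $p$ be a prime, let $j\geq 0$, and let $c$ be an integer not divisible by $p$. Let $M$ be an integer matrix of size $k\times k$ with
  \begin{align*}
    M\equiv c\,p^j\,(J-I) \pmod{p^{j+1}}.
  \end{align*}
  Then $k\leq\rank_{\bbQ}(M)+1$.
\end{lemma}
\begin{proof}
  The matrix $M'=p^{-j}M$ has integer entries and is congruent to $c(J-I)$ modulo $p$. As $I$ has rank $k$ and $J$ has rank $1$, we have $\rank_p(M')\geq k-1$. A minor of $M'$ that is nonzero modulo $p$ is nonzero. Hence $\rank_{\bbQ}(M)=\rank_{\bbQ}(M')\geq k-1$.
\end{proof}

The bound in Lemma \ref{lem:rank_bound} does not depend on $j$. For $p=2$ the residue $c$ plays no role either. So a single matrix of small rational rank controls the cliques of many graphs at once, one for each $j$, and $\ell$ of these graphs cover all entries in an interval of length about $2^\ell$.

Several ingredients have appeared before. For $j=0$ our use of the lemma is a form of the theorem of Graham, Rothschild and Straus \cite{Graham1974} on points at pairwise odd distances. Balachandran, Mathew and Mishra \cite{Balachandran2019} split set systems according to a $p$-adic valuation before applying a rank bound. Conlon and Ferber \cite{Conlon2021} colour pairs of vectors over a prime field $\bbF_q$ by their nonzero inner products and bound the cliques by the rank of $J-I$. This costs $q-1$ colours, and the orthogonal pairs are then treated at random. We work modulo $q=2^\ell$ instead, which costs only $\log q$ colours. We avoid the orthogonal pairs by taking short integer vectors, as in the matching vector families of Dvir, Gopalan and Yekhanin \cite{Dvir2011}.

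\section{Two Sets of Lattice Points}

For a positive integer $m$ let $\nu(m)$ be the exponent of the largest power of $2$ that divides $m$. Note that
\begin{align}\label{eq:valuation}
  \nu(m)=j \quad\text{if and only if}\quad m\equiv 2^j \pmod{2^{j+1}}.
\end{align}
We write $\langle x,y\rangle$ for the standard inner product on $\bbZ^N$, and
\begin{align*}
  w(x,y)=\langle x-y,x-y\rangle=\sum_{i=1}^N(x_i-y_i)^2
\end{align*}
for the squared distance.

\begin{definition}\label{def:colouring}
  Let $X$ be a finite subset of $\bbZ^N$. The \emph{valuation colouring} of $X$ gives each pair of distinct points $x,y\in X$ the colour $\nu(w(x,y))$.
\end{definition}

We shall use two choices of $X$. For $1\leq k\leq N$, let $X(N,k)$ be the set of all vectors in $\{0,1\}^N$ with exactly $k$ ones. For $R\geq 2$, let $D(N,R)$ be the set of all vectors in $\{0,1,\ldots,R-1\}^N$ with even coordinate sum.

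\begin{lemma}\label{lem:colours}
  \begin{enumerate}[(a)]
    \item We have $|X(N,k)|=\binom{N}{k}$. If $k<2^\ell$, then all colours of the valuation colouring of $X(N,k)$ lie in $\{1,\ldots,\ell\}$.
    \item We have $|D(N,R)|=\lceil R^N/2\rceil$. If $N(R-1)^2<2^{\ell+1}$, then all colours of the valuation colouring of $D(N,R)$ lie in $\{1,\ldots,\ell\}$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  The size of $X(N,k)$ is clear. In $\{0,\ldots,R-1\}^N$, the number of vectors with even sum minus the number of vectors with odd sum is
  \begin{align*}
    \Big(\sum_{a=0}^{R-1}(-1)^a\Big)^N\in\{0,1\}.
  \end{align*}
  This gives the size of $D(N,R)$.

  Let $x$ and $y$ be distinct points, both in $X(N,k)$ or both in $D(N,R)$. Their coordinate sums have the same parity, so
  \begin{align*}
    w(x,y)\equiv\sum_{i=1}^N(x_i-y_i)\equiv 0\pmod 2.
  \end{align*}
  Moreover, $w(x,y)\leq 2k$ in the first case and $w(x,y)\leq N(R-1)^2$ in the second. Under either hypothesis $w(x,y)$ is an even number with $0<w(x,y)<2^{\ell+1}$. Hence $1\leq\nu(w(x,y))\leq\ell$.
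\end{proof}

\section{Ranks of the Distance Matrices}

The next result bounds the monochromatic cliques in terms of the dimension alone. It holds for every colour and for every set of lattice points.

\begin{prop}\label{prop:cliques}
  Let $j\geq 0$. Let $Y$ be a finite subset of $\bbZ^N$ with $\nu(w(x,y))=j$ for all distinct $x,y\in Y$. Then $|Y|\leq N+2$.
\end{prop}
\begin{proof}
  We may assume that $|Y|\geq 2$. Fix $z\in Y$ and let $M$ be the matrix indexed by $Y\setminus\{z\}$ with entries
  \begin{align*}
    M_{xy}=2\langle x-z,y-z\rangle=w(x,z)+w(y,z)-w(x,y).
  \end{align*}
  As $M$ is twice the Gram matrix of a set of vectors in $\bbZ^N$, we have $\rank_{\bbQ}(M)\leq N$. By \eqref{eq:valuation}, the diagonal entries satisfy
  \begin{align*}
    M_{xx}=2w(x,z)\equiv 0\pmod{2^{j+1}},
  \end{align*}
  and for $x\neq y$ we have
  \begin{align*}
    M_{xy}\equiv 2^j+2^j-2^j= 2^j\pmod{2^{j+1}}.
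  \end{align*}
  So $M\equiv 2^j(J-I)\pmod{2^{j+1}}$, and Lemma \ref{lem:rank_bound} gives $|Y|-1\leq N+1$.
\end{proof}

\begin{rem}
  It is essential that we restrict to the clique before reducing modulo $2$. Suppose that the adjacency matrices $A_1,\ldots,A_\ell$ of the colour classes of an $\ell$-colouring of $K_n$ all have $2$-rank at most $N$. The entrywise product of the matrices $J-A_i$ is $I$, and rank is submultiplicative under this product. Hence $n\leq(N+1)^\ell$, which is far below \eqref{eq:main}. So some of our colour classes have large $2$-rank. The matrix $2^{-j}M$ is integral on a clique of colour $j$, but in general it is not integral on all of $X$.
\end{rem}

\subsection{Proof of Theorem~\ref{thm_ramsey}}

For (a), take the valuation colouring of $X(N,k)$ with $k=2^\ell-1$. For (b), take the valuation colouring of $D(N,R)$. Here $R\geq 2$ because $2^{\ell+1}>N$, and $R-1<\sqrt{2^{\ell+1}/N}$ gives $N(R-1)^2<2^{\ell+1}$. In both cases Lemma \ref{lem:colours} shows that there are at most $\ell$ colours and that the number of vertices is as stated. By Proposition \ref{prop:cliques}, a monochromatic clique has at most $N+2=t-1$ vertices.

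Next we check \eqref{eq:main}. From $R\geq 2$ we obtain $n\geq 2^{N-1}=2^{t-4}$. From $R^2\geq 2^{\ell+1}/N$ and $N\geq 2$ we obtain
\begin{align}\label{eq:size}
  \log n\geq\frac N2(\ell+1-\log N)-1\geq\frac N2(\ell-\log N),
\end{align}
and the second inequality in \eqref{eq:main} follows as $N<t$.

It remains to see that the colourings are explicit. In (a) we name a vertex by its support, which takes $O(k\log N)$ bits. As $1\leq k\leq N/2$, we have $n\geq\max\{N,2^k\}$, so this is $O(\log^2 n)$. In (b) we name a vertex by its coordinates, which takes $O(N\log R)=O(\log n)$ bits. In both cases the colour of $\{x,y\}$ is the number of trailing zeros in the binary expansion of $w(x,y)$, and this is computed in time polynomial in the length of the names.
\qed

\subsection{Proof of Theorem~\ref{thm_shannon}}

We use the following standard passage from colourings to strong powers, see \cite{Erdos1971,Alon1995}.

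\begin{lemma}\label{lem:capacity}
  Let $\chi$ be a colouring of the pairs of an $n$-set $X$ with colours $1,\ldots,\ell$ and without a monochromatic $K_t$. Let $G$ be the graph on $X\times\{1,\ldots,\ell\}$ in which distinct vertices $(x,i)$ and $(y,j)$ are non-adjacent if and only if $i=j$ and $\chi(x,y)=i$. Then $\alpha(G)<t$ and $\Theta(G)\geq n^{1/\ell}$.
\end{lemma}
\begin{proof}
  An independent set of $G$ lies in $X\times\{i\}$ for some $i$, and it corresponds to a clique of colour $i$. So $\alpha(G)<t$. For $x\in X$ consider the vertex $((x,1),\ldots,(x,\ell))$ of $G^\ell$. If $x\neq y$, then the vertices belonging to $x$ and $y$ are distinct and non-adjacent in coordinate $\chi(x,y)$. Hence $\alpha(G^\ell)\geq n$.
\end{proof}

Put $N=t-3$ and $\ell=\lceil\varepsilon^{-1}\log N\rceil$. Then $2^{\ell+1}>N$, so we can apply Lemma \ref{lem:capacity} to the colouring of Theorem \ref{thm_ramsey} (b). The resulting graph $G$ is explicit and has $\alpha(G)<t$. By \eqref{eq:size},
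\begin{align*}
  \log\Theta(G)\geq\frac{\log n}{\ell}\geq\frac N2\Big(1-\frac{\log N}{\ell}\Big)\geq(1-\varepsilon)\frac N2.
\end{align*}
Finally, $R\leq 2^{\ell/2+1}$, so $G$ has at most $\ell R^N=2^{O(\varepsilon^{-1}t\log t)}$ vertices.
\qed

\section{Final Remarks}

It is natural to ask if a better set of lattice points would give an exponential bound with fewer colours. For colourings by consecutive valuations the answer is negative, by the polynomial argument of Frankl and Wilson \cite{Frankl1981}.

\begin{prop}\label{prop:limit}
  Let $X$ be a finite subset of $\bbZ^N$ whose valuation colouring only uses colours from $\{a,\ldots,a+\ell-1\}$, and put $k=2^\ell-1$. Then $|X|\leq\binom{N+2+k}{k}$.
\end{prop}
\begin{proof}
  Let $W$ be the matrix indexed by $X$ with entries $2^{-a}w(x,y)$. Its entries are integers. They are zero on the diagonal, and elsewhere they are positive and not divisible by $2^\ell$. As $w(x,y)=\langle x,x\rangle+\langle y,y\rangle-2\langle x,y\rangle$, we can write $W_{xy}=\langle u_x,v_y\rangle$ with $u_x,v_y\in\bbQ^{N+2}$.

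  Apply the polynomial $P(z)=\binom{z-1}{k}$ to each entry of $W$, and call the result $W'$. We have $P(0)=(-1)^k$. By Lucas' theorem, $P(z)$ is even if $z$ is a positive integer not divisible by $2^\ell$. So $W'\equiv I\pmod 2$, and $W'$ has rank $|X|$ over $\bbQ$. On the other hand, each row of $W'$ is given by a polynomial of degree at most $k$ in the $N+2$ coordinates of $v_y$. These polynomials form a space of dimension $\binom{N+2+k}{k}$.
\end{proof}

For fixed $\ell$ and $N\to\infty$, part (a) of Theorem \ref{thm_ramsey} attains this bound up to a factor $1+o(1)$. If $2^\ell=o(N)$, then the bound is $2^{o(N)}$. So such a colouring needs $\log N-O(1)$ colours to be exponential in $N$, and Erd\H{o}s's original problem requires a further idea.

For very large $\ell$ other methods are available. A good $2$-colouring on $2^{t/2}$ vertices can be found in time $2^{O(t^2)}$ by the method of conditional expectations. Its powers can therefore be written down in time polynomial in $n$ once $\ell$ is of order $t$, but this only makes them explicit in our sense when $\ell$ is exponential in $t^2$. Also, OpenAI \cite{OpenAI2026} announced that $r(3;\ell)\geq\ell^{\Omega(\ell)}$. For fixed $t$ and $\ell\to\infty$ this is larger than \eqref{eq:main}, and it shows that $\Theta(G)$ is not bounded in terms of $\alpha(G)$. The point of Theorem \ref{thm_shannon} is that its graphs are explicit and small.

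Theorem \ref{thm_ramsey} also has a consequence for hypergraphs. The stepping-up construction of Erd\H{o}s and Hajnal (see \cite{Graham1990}) turns an $\ell$-colouring of $K_n$ without a monochromatic $K_t$ into a $2\ell$-colouring of the triples of a set of size $2^n$ without a monochromatic subset of size $t+1$. It preserves explicitness. So with $2\lfloor\log t\rfloor$ colours we obtain an explicit colouring of this kind on at least $2^{2^{t-4}}$ points.

\end{document}
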